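\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mub}{\mu_{\rm bif}}

\title{{\bf The bifurcation measure is exponentially mixing of all orders}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In any holomorphic family of endomorphisms of $\Pp^q(\Cc)$, we show that the orbits of marked points are exponentially mixing of all orders with respect to the bifurcation measure itself, with the optimal rate. We also obtain a central limit theorem, and we prove that for almost every rational map with respect to the bifurcation measure, every critical value has the same Lyapunov exponent as the measure of maximal entropy. In particular, almost every such map is Collet--Eckmann.
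\end{abstract}

Classification: 37A25, 37F46, 37F80.

\section*{Introduction}

An endomorphism $f$ of $\Pp^q=\Pp^q(\Cc)$ of degree $d\geq 2$ has a unique measure of maximal entropy $\mu_f$ (see \cite{FS} and \cite{BD2}). Its smallest Lyapunov exponent $\chi_{\min}(f)$ is at least $\frac12\log d$ (see \cite{BD1}). We write $L(f)$ for the sum of its $q$ exponents. Dinh, Nguyen and Sibony proved that $\mu_f$ is exponentially mixing of all orders (see \cite{DNS} and \cite{DS}).

These objects have counterparts in parameter spaces. Consider a holomorphic family $(f_\lambda)_{\lambda\in\Lambda}$ of endomorphisms of $\Pp^q$ of degree $d\geq2$ over a complex manifold $\Lambda$, together with marked points, that is, holomorphic maps $a_1,\dots,a_k:\Lambda\to\Pp^q$. Put $Y=(\Pp^q)^k$, $l=qk$ and
$$\fa_n(\lambda)=\big(f_\lambda^n(a_1(\lambda)),\dots,f_\lambda^n(a_k(\lambda))\big)\in Y .$$
Each $a_i$ has a bifurcation current $T_{a_i}$. When $\dim\Lambda=l$, the product $\mub=T_{a_1}^q\wedge\dots\wedge T_{a_k}^q$ is the bifurcation measure (see \cite{DeM}, \cite{BB} and \cite{DF}). De Th\'elin, Gauthier and Vigny showed in \cite{DGV} that it has maximal entropy in a suitable sense.

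The study of its mixing properties was started by De Th\'elin. Assume that the family and the marked points are algebraic, with $\Lambda$ quasi-projective of dimension $l$ and $\mub\neq0$. Let $\sigma$ be the restriction to a compact set of a locally moderate measure on an open subset of $Y$. Then, for $1<p<\infty$, $0\leq\nu\leq2$ and $W\Subset\Lambda$, Theorem 1 of \cite{DT} states that
\begin{equation}\label{DT}
\left|\int\varphi\,\psi(\fa_n)\,\frac{\fa_n^*\sigma}{d^{ln}}-\int\psi\,d\sigma\int\varphi\,d\mub\right|\leq Cd^{-n\nu/2}|\psi|_{L^p(\sigma)}|\varphi|_{C^\nu}
\end{equation}
for $\psi$ dsh and $\varphi$ supported in $\overline W$. Here the correlation is computed with the measure $d^{-ln}\fa_n^*\sigma$, which changes with $n$. For a single endomorphism this makes no difference, because $d^{-qn}(f^n)^*\mu_f=\mu_f$. There is no such identity in a parameter space, and (\ref{DT}) does not describe the orbits of the marked points at a $\mub$-typical parameter.

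In this article we prove mixing for $\mub$ itself, at all orders, with no loss in the rate and with no algebraicity assumption. We also allow any dimension $m=\dim\Lambda\geq l$. Let $R$ be a \emph{H\"older current} of bidegree $(m-l,m-l)$ on $\Lambda$. By this we mean that locally $R=dd^cu_1\wedge\dots\wedge dd^cu_{m-l}$, with $u_j$ H\"older continuous and psh. We set
$$\mu=T_{a_1}^q\wedge\dots\wedge T_{a_k}^q\wedge R .$$
If $m=l$, then $R=1$ and $\mu=\mub$. If $R$ is a power of a K\"ahler form, then $\mu$ is the trace measure of $T_{a_1}^q\wedge\dots\wedge T_{a_k}^q$. Let $\fm_\lambda=\mu_{f_\lambda}^{\otimes k}$, a probability measure on $Y$. For a function $\Phi$ on $\Lambda\times Y^r$, write
$$\overline\Phi(\lambda)=\int_{Y^r}\Phi(\lambda,\cdot)\,d\fm_\lambda^{\otimes r}.$$

\begin{Thm}\label{main}
Let $W\Subset\Lambda$, $r\geq1$ and $0\leq\nu\leq2$. There is a constant $C$ such that
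$$\left|\int\Phi\big(\lambda,\fa_{n_1}(\lambda),\dots,\fa_{n_r}(\lambda)\big)\,d\mu(\lambda)-\int\overline\Phi\,d\mu\right|\leq C\,d^{-\Delta\nu/2}\,|\Phi|_{C^\nu}$$
for all integers $0=n_0\leq n_1\leq\dots\leq n_r$ and every $\Phi\in C^\nu(\Lambda\times Y^r)$ supported in $\overline W\times Y^r$, where $\Delta=\min_{1\leq j\leq r}(n_j-n_{j-1})$.
\end{Thm}

For instance, $\int\varphi\,\psi(\fa_n)\,d\mub$ converges to $\int\varphi(\lambda)\langle\fm_\lambda,\psi\rangle\,d\mub(\lambda)$ at the speed $d^{-n\nu/2}$. The rate in Theorem \ref{main} cannot be improved, for any $d$ and any $\nu$ (see paragraph \ref{optimal}). As in (\ref{DT}), the observables have compact support in the parameter; we do not study the behaviour of $C$ when $W$ exhausts $\Lambda$.

Theorem \ref{main} also extends (\ref{DT}) to all orders. De Th\'elin's theorem is the case $r=0$ of the next statement.

\begin{Cor}\label{corDT}
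Assume that the family and the marked points are algebraic, with $\Lambda$ smooth and quasi-projective of dimension $l$. Take $\sigma,p,\nu,W$ as in (\ref{DT}) and $r\geq0$. There is a constant $C$ such that
$$\left|\int\Phi(\lambda,\fa_{n_1},\dots,\fa_{n_r})\,\psi(\fa_n)\,\frac{\fa_n^*\sigma}{d^{ln}}-\int\psi\,d\sigma\int\overline\Phi\,d\mub\right|\leq Cd^{-\Delta\nu/2}|\psi|_{L^p(\sigma)}|\Phi|_{C^\nu}$$
for $\psi\in L^p(\sigma)$, $\Phi$ as in Theorem \ref{main} and $0=n_0\leq\dots\leq n_r\leq n_{r+1}=n$, where $\Delta=\min_{1\leq j\leq r+1}(n_j-n_{j-1})$.
\end{Cor}

We first prove Theorem \ref{main} up to a polynomial factor. This is enough to describe typical parameters, and that description is then used to remove the factor. Norms and Jacobians are taken in the Fubini--Study metric.

\begin{Thm}\label{typical}
For $\mu$-almost every $\lambda$, the following two properties hold.
\begin{enumerate}
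\item[(1)] The measures $\frac1N\sum_{n<N}\delta_{\fa_n(\lambda)}$ converge to $\fm_\lambda$.
\item[(2)] The orbit of each $a_i(\lambda)$ visits the critical set of $f_\lambda$ finitely many times. If $z$ is a point of this orbit which comes after all these visits, then
$$\lim_{n\to\infty}\frac1n\log|\Jac f_\lambda^n(z)|=L(f_\lambda),\qquad \limsup_{n\to\infty}\frac1n\log\|(Df_\lambda^n(z))^{-1}\|\leq-\chi_{\min}(f_\lambda).$$
\end{enumerate}
Moreover, the central limit theorem holds in the following form.
\begin{enumerate}
\item[(3)] Let $\psi$ be a real, locally H\"older function on $\Lambda\times Y$, and let $V(\lambda)$ be the asymptotic variance of $\psi(\lambda,\cdot)$ for the system $(f_\lambda\times\dots\times f_\lambda,\fm_\lambda)$. Under any probability measure $\mu'\ll\mu$, the law of
$$\frac1{\sqrt N}\sum_{n<N}\big(\psi(\lambda,\fa_n(\lambda))-\overline\psi(\lambda)\big)$$
converges to the mixture of normal laws $\int\mathcal N(0,V(\lambda))\,d\mu'(\lambda)$.
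\end{enumerate}
\end{Thm}

\begin{Cor}\label{corCE}
For almost every class $[f]$ with respect to the bifurcation measure of the moduli space of rational maps of degree $d$, the orbit of every critical point $c$ is equidistributed with respect to $\mu_f$, and
$$\lim_{n\to\infty}\frac1n\log\|Df^n(f(c))\|=L(f)\geq\frac{\log d}2 .$$
In particular, $f$ is Collet--Eckmann. The same holds for the finite critical points in the moduli space of polynomials of degree $d$.
\end{Cor}

This solves the problem on parametric Lyapunov exponents raised in the introduction of \cite{DGV}. For the family $z^d+\lambda$, the value of the exponent was found by Graczyk and \'Swi\k{a}tek (see \cite{GS}). Dujardin and Favre proved in \cite{DF} that $\mub$-almost every polynomial is topologically Collet--Eckmann. For one marked point in an algebraic family of rational maps, the lower bound $\frac12\log d$ was obtained in \cite{DGV2}, almost everywhere for the trace measure of the bifurcation current. Recurrence to the critical set at typical parameters of an algebraic curve is studied by Ji and Xie in \cite{JX}. A set of Collet--Eckmann maps of positive volume in the support of $\mub$ is constructed in \cite{AGMV}. For limit theorems in parameter spaces of interval maps, see Schnellmann \cite{Sch}.

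Several of our tools come from earlier work. Smoothing a current by automorphisms, and paying for it with the H\"older continuity of the Green function, is a method of Dinh and Sibony (see \cite{DS2}). The passage from multiple mixing to the central limit theorem adapts the clustering argument of Bj\"orklund and Gorodnik \cite{BG}. Volume estimates in terms of the multiplicity of the Jacobian are used by Favre and Jonsson \cite{FJ} and by Guedj \cite{Gu}. The proof of Corollary \ref{corDT} combines Theorem \ref{main} with the argument of \cite{DT}.

The paper is organized as follows. In the first section, after some preliminaries, we prove the weaker mixing estimate and deduce Theorem \ref{typical}. In the second one we prove Theorem \ref{main} and its optimality. The corollaries are proved in the third.

\section{Proof of Theorem \ref{typical}}

\subsection{Preliminaries}

We normalize $dd^c$ so that $dd^c\log|z|=\delta_0$ in $\Cc$. The letters $C$ and $c$ denote positive constants which may change from line to line. Test functions are real. All the products of currents below have continuous potentials. They are therefore continuous under uniform convergence of the potentials, and they give no mass to proper analytic sets (see \cite{Dem}).

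\begin{Lem}\label{CLN}
Let $E$ be a compact subset of an open set $D\subset\Cc^N$. Let $u_j,u_j'$ $(1\leq j\leq N)$ be continuous psh functions on $D$, bounded in modulus by $B$, and let $w$ be a bounded continuous psh function. There is $C=C(E,D,B)$ such that
$$\int_Edd^cw\wedge dd^cu_2\wedge\dots\wedge dd^cu_N\leq C\|w\|_\infty$$
and such that, if $\varphi$ is $C^2$, supported in $E$, with $\pm dd^c\varphi\leq dd^cw$, then
$$\left|\int\varphi\,\Big(\bigwedge_jdd^cu_j-\bigwedge_jdd^cu_j'\Big)\right|\leq C\|w\|_\infty\max_j\|u_j-u_j'\|_\infty .$$
\end{Lem}

\begin{proof}
The first assertion is the Chern--Levine--Nirenberg inequality. By Stokes' formula, the second integral equals
$$\sum_j\int(u_j-u_j')\,dd^c\varphi\wedge\bigwedge_{i<j}dd^cu_i\wedge\bigwedge_{i>j}dd^cu_i',$$
and we apply the first assertion to each term.
\end{proof}

A measure $\sigma$ is \emph{locally moderate} if, for every open set $D$, every compact set $E\subset D$ and every compact family $\mathcal F$ of psh functions on $D$, there are $C,c>0$ with $\int_Ee^{-cv}d\sigma\leq C$ for all $v\in\mathcal F$. By \cite{DNS}, the measure $(dd^cu)^N$ is locally moderate when $u$ is a H\"older continuous psh function in dimension $N$. We need this with uniform constants.

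\begin{Lem}\label{moderate}
Let $E\subset D\subset\Cc^N$ and $\mathcal F$ be as above, and let $0<\gamma\leq1$. There are $C,c>0$ such that
$$(dd^cu_1\wedge\dots\wedge dd^cu_N)\big(E\cap\{v<-t\}\big)\leq Ce^{-ct}$$
for all $t\geq0$, $v\in\mathcal F$ and all psh functions $u_i$ with $|u_i|_{C^\gamma(D)}\leq1$.
\end{Lem}

\begin{proof}
Otherwise, for each $j\geq 1$ there are $u_{i,j}$, $v_j$ and $t_j$ for which the left-hand side exceeds $j2^{jN}e^{-t_j/j}$. The function $u=\sum_{i,j}2^{-j}u_{i,j}$ is H\"older and psh, and $(dd^cu)^N(E\cap\{v_j<-t_j\})>je^{-t_j/j}$ for all $j$. So $(dd^cu)^N$ is not locally moderate, a contradiction.
\end{proof}

We will also use \emph{interpolation} in the following elementary form. If a linear form is bounded by $C\|\Phi\|_\infty$ and by $C\delta|\Phi|_{C^2}$, then it is bounded by $C'\delta^{\nu/2}|\Phi|_{C^\nu}$ for $0\leq\nu\leq2$. One sees this by regularizing $\Phi$ at the scale $\sqrt\delta$, which enlarges its support only slightly.

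\subsection{Background in bifurcation theory}\label{background}

We refer to \cite{BB}, \cite{DF} and \cite{DS} for the constructions recalled here. Theorems \ref{main} and \ref{typical} are local in $\lambda$. So we may assume that $\Lambda$ is a bounded convex open set in $\Cc^m$, that $R=dd^cu_1\wedge\dots\wedge dd^cu_{m-l}$ with $u_j$ H\"older on $\Lambda$, and that the family and the marked points have holomorphic lifts $\widetilde f_\lambda$, $\widetilde a_i(\lambda)$ to $\Cc^{q+1}\setminus\{0\}$ for $\lambda$ near $\overline\Lambda$.

\emph{In all the estimates of this section, the constants depend on $R$ only through an upper bound for the norms $\|u_j\|_\infty$.} This will matter in Section 2.

The Green function $G(\lambda,z)=\lim d^{-n}\log\|\widetilde f_\lambda^n(z)\|$ is psh and satisfies $G(\lambda,\widetilde f_\lambda(z))=d\,G(\lambda,z)$. The function $g=G-\log\|z\|$ is $\alpha$-H\"older on $\overline\Lambda\times\Pp^q$ for some $0<\alpha\leq1$. With $\widetilde a_{i,n}(\lambda)=\widetilde f^n_\lambda(\widetilde a_i(\lambda))$, we have
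$$T_{a_i}=dd^cG_i,\qquad\text{where}\quad G_i(\lambda)=G(\lambda,\widetilde a_i(\lambda))=d^{-n}G(\lambda,\widetilde a_{i,n}(\lambda)).$$
Let $\omega_Y$ be the sum of the Fubini--Study forms of the factors of $Y$, let $\beta=dd^c|\lambda|^2$, and put $w_n=|\lambda|^2+\sum_i\log\|\widetilde a_{i,n}\|$. Then
\begin{equation}\label{wn}
dd^cw_n=\beta+\fa_n^*\omega_Y,\qquad\|w_n\|_\infty\leq Cd^n .
\end{equation}

On $\Lambda\times Y$, consider the map $F(\lambda,y)=(\lambda,f_\lambda(y_1),\dots,f_\lambda(y_k))$. Fix $M\geq2$ such that $F$ is $M$-Lipschitz and $|\psi\circ F^n|_{C^\nu}\leq CM^n|\psi|_{C^\nu}$ for $0\leq \nu\leq2$. Let $\widehat T_i$ be the current whose local potentials are $G(\lambda,z_i)$, with $z_i$ a local lift of $y_i$, and set
$$S=\widehat T_1^q\wedge\dots\wedge\widehat T_k^q .$$
We omit pull-backs by projections from the notation. Approximating $G$ by $d^{-n}\log\|\widetilde f^n_\lambda\|$, we get, for $\psi$ continuous with compact support,
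\begin{equation}\label{S}
\widehat T_i\wedge S=0,\qquad F^*S=d^lS,\qquad\int\psi\,S\wedge\mu=\int\overline\psi\,d\mu .
\end{equation}
Lemma \ref{CLN}, applied in charts of $Y$, gives $|\langle\fm_\lambda-\fm_{\lambda'},\psi\rangle|\leq C|\lambda-\lambda'|^\alpha|\psi|_{C^2(Y)}$. By interpolation, for $\psi$ defined on $\Lambda\times Y$ and $0<\nu\leq1$,
\begin{equation}\label{bar}
|\overline\psi|_{C^{\alpha\nu/2}}\leq C|\psi|_{C^\nu}.
\end{equation}

We cover $Y$ by finitely many open sets $U\subset\Cc^l$, each of which is a product of $k$ balls in standard affine charts of $\Pp^q$. We call $D=\Lambda\times U$ a \emph{chart}. Put
$$J=\log|\Jac F|,\qquad H=\log\|(D_yF)^{-1}\|,$$
where $D_yF$ is the differential along the fibers. Then $-C\leq H\leq C-J$. In a chart, $J=\log|h|+O(1)$, where $h$ is holomorphic near $\overline D$ and does not vanish identically on any fiber. Lemma \ref{moderate} thus gives, for $\lambda\in\Lambda$ and $t\geq0$,
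\begin{equation}\label{tail}
\fm_\lambda\big(\{J(\lambda,\cdot)<-t\}\big)\leq Ce^{-ct},\qquad\vol\big(\{J<-t\}\big)\leq Ce^{-ct}.
\end{equation}

\subsection{A first mixing estimate}\label{first}

Fix a chart $D$ and a compact set $E\subset D$. Given $n$ and a $C^2$ function $\Psi$ supported in $E$, we want to compare
$$I=\int\Psi(\lambda,\fa_n(\lambda))\,d\mu\qquad\text{and}\qquad\overline I=\int\overline\Psi\,d\mu .$$
The number $I$ is the integral of $d^{-ln}\Psi\,S\wedge R$ over the graph of $\fa_n$. We will spread this graph over a tube of radius $e^{-s}$, $s\in\Nn$.

Choose a smooth psh function $\phi$ on $\Cc^q$ with $\phi(x)=\log|x|$ for $|x|\geq1$. Then $\rho=\bigwedge_i(dd^c\phi(t_i))^q$ is a smooth probability measure on $(\Cc^q)^k$, supported in the set $\mathbb B=\{|t_i|\leq1\text{ for all }i\}$. For $z=(z_0,z')\in\Cc^{q+1}\setminus\{0\}$ and $x\in\Cc^q$, put
$$\phi_s(z,x)=\phi\big(e^s(x-z'/z_0)\big)+\log(e^{-s}|z_0|).$$
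This function equals $\log|z_0x-z'|$ where $|z_0x-z'|\geq e^{-s}|z_0|$. So it extends to a smooth psh function across $\{z_0=0\}$. For $x$ in a bounded set, $\phi_s-\log\|z\|$ is a function of $([z],x)$ which is $O(1+s)$ and has Lipschitz constant $O(e^s)$. Therefore the smooth psh functions
$$P_{i,s}(\lambda,y)=d^{-n}\phi_s(\widetilde a_{i,n}(\lambda),y_i)$$
satisfy, on $D$,
\begin{equation}\label{P}
|P_{i,s}-G_i|\leq C(1+s)d^{-n}.
\end{equation}
We define
$$I_s=\int\Psi\,\bigwedge_i(dd^cP_{i,s})^q\wedge S\wedge R .$$

There is a second expression for $I_s$. For $t\in(\Cc^q)^k$, let $\tau_t$ be the automorphism of $Y$ which extends the translation by $t$. On the $i$-th factor it lifts to $\tau_{t_i}(z_0,z')=(z_0,z'+z_0t_i)$. The function
$$G_i^t(\lambda)=d^{-n}G\big(\lambda,\tau_{t_i}\widetilde a_{i,n}(\lambda)\big)$$
is psh in $(\lambda,t)$. Since $g$ is $\alpha$-H\"older, for $t$ in a bounded set we have
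\begin{equation}\label{Gt}
|G_i^t-G_i|\leq C|t|^\alpha d^{-n}.
\end{equation}
Put $\mu^t=\bigwedge_i(dd^c_\lambda G_i^t)^q\wedge R$ and $\varepsilon=e^{-s}$. Above the open set $\{\lambda:\fa_n(\lambda)\in\Cc^l\}$, we can use the coordinates $(\lambda,t)$ given by
\begin{equation}\label{coord}
y=\fa_n(\lambda)+\varepsilon t .
\end{equation}
In these coordinates, $dd^cP_{i,s}=d^{-n}dd^c\phi(t_i)$ and $\widehat T_i=d^ndd^cG_i^{\varepsilon t}$. The form $\Psi\bigwedge_i(dd^cP_{i,s})^q$ is supported above this open set, because $(dd^c\log|x|)^q=0$ on $\Cc^q\setminus\{0\}$. Hence Fubini's theorem, applied first to smooth approximations of $G$, gives
\begin{equation}\label{average}
I_s=\int\left(\int\Psi\big(\lambda,\tau_{\varepsilon t}\fa_n(\lambda)\big)\,d\mu^{\varepsilon t}(\lambda)\right)d\rho(t).
\end{equation}

\begin{Lem}\label{smoothing}
We have $|I-I_s|\leq Ce^{-\alpha s}|\Psi|_{C^2}$. If $w$ is a continuous psh function on $D$ with $\pm dd^c\Psi\leq dd^cw$, then
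$$|I_s-\overline I|\leq C(1+s)\,d^{-n}\,(\|w\|_\infty+\|\Psi\|_\infty).$$
\end{Lem}

\begin{proof}
The measures $\mu^{\varepsilon t}$, $t\in\mathbb B$, have locally uniformly bounded mass. In (\ref{average}), replacing the integrand by $\varphi(\lambda)=\Psi(\lambda,\fa_n(\lambda))$ therefore costs at most $C\varepsilon|\Psi|_{C^1}$. Next, $\pm dd^c\varphi\leq C|\Psi|_{C^2}\,dd^cw_n$. By Lemma \ref{CLN}, (\ref{wn}) and (\ref{Gt}), replacing $\mu^{\varepsilon t}$ by $\mu$ costs at most $C|\Psi|_{C^2}\,d^n\cdot\varepsilon^\alpha d^{-n}$. This proves the first inequality.

By (\ref{S}), $\overline I=\int\Psi\bigwedge_i(dd^cG_i)^q\wedge S\wedge R$. If $s\leq d^n$, the $P_{i,s}$ are uniformly bounded, and the second inequality follows from (\ref{P}) and Lemma \ref{CLN}. If $s>d^n$, it is enough to note that $|I_s|+|\overline I|\leq C\|\Psi\|_\infty$, by (\ref{average}).
\end{proof}

\begin{Prop}\label{weak}
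Theorem \ref{main} holds with $\big((1+n_r)d^{-\Delta}\big)^{\nu/2}$ in place of $d^{-\Delta\nu/2}$.
\end{Prop}

\begin{proof}
By interpolation we may take $\nu=2$ and $|\Phi|_{C^2}\leq1$. We first deal with the last variable. Put $n=n_r$, $n'=n_{r-1}$ and
\begin{equation}\label{Psi}
\Psi(\lambda,y)=\Phi\big(\lambda,\fa_{n_1}(\lambda),\dots,\fa_{n_{r-1}}(\lambda),y\big).
\end{equation}
After multiplying $\Phi$ by a fixed partition of unity in $(\lambda,y)$, we may assume that $\Psi$ is supported in $E$. With $w=w_{n_0}+\dots+w_{n_{r-1}}$, which depends on $\lambda$ only, we have
\begin{equation}\label{ddcPsi}
\pm dd^c\Psi\leq C(dd^cw+\omega_Y),\qquad\|w\|_\infty\leq Cd^{n'},\qquad|\Psi|_{C^2}\leq Ce^{Cn}.
\end{equation}
The form $\omega_Y$ has a bounded potential on $D$. So Lemma \ref{smoothing} gives an integer $s_n\leq C(1+n)$ such that
\begin{equation}\label{ends}
|I-I_{s_n}|\leq Cd^{-n},\qquad|I_s-\overline I|\leq C(1+s)d^{n'-n}\quad\text{for all }s .
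\end{equation}
It follows that
\begin{equation}\label{onestep}
|I-\overline I|\leq C(1+n)\,d^{n'-n}.
\end{equation}

Now, for $0\leq j\leq r$, let
$$I^{(j)}=\iint\Phi\big(\lambda,\fa_{n_1}(\lambda),\dots,\fa_{n_j}(\lambda),y^{j+1},\dots,y^r\big)\,d\fm_\lambda^{\otimes(r-j)}\,d\mu(\lambda).$$
We have to estimate $I^{(r)}-I^{(0)}$. Regard $\Lambda'=\Lambda\times Y^{r-j}$ as a new parameter space, with the same family and the same marked points. Let $R'$ be the product of $R$ with the $r-j$ copies of $S$ corresponding to $y^{j+1},\dots,y^r$. It is a H\"older current of bidimension $(l,l)$ on $\Lambda'$. By (\ref{S}), the associated measure is $d\fm_\lambda^{\otimes(r-j)}d\mu(\lambda)$. Thus $I^{(j)}-I^{(j-1)}$ is a difference $I-\overline I$ for $(\Lambda',R')$, with $n=n_j$ and $n'=n_{j-1}$. We apply (\ref{onestep}), using a partition of unity on $\Lambda'$, and we sum over $j$.
\end{proof}

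\subsection{Recurrence and deviations}

Fix $W\Subset\Lambda$, and write $x_n=x_n(\lambda)=(\lambda,\fa_n(\lambda))$, so that $x_{n+1}=F(x_n)$.

\begin{Lem}\label{recurrence}
For $n\geq0$ and $t\geq1$,
$$\mu\big(\{\lambda\in W:J(x_n)<-t\}\big)\leq C\big(e^{-ct}+(n+t)d^{-n}\big).$$
\end{Lem}

\begin{proof}
It is enough to bound, for $t\geq2$, the measure of the set where $x_n$ lies in a given compact subset of a chart $D$ and $|h(x_n)|<e^{-t}$. Let $0\leq\theta\leq1$ be a cut-off function in $D$, equal to $1$ on this compact set. Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $]-\infty,-3/2]$ and to $0$ on $[-1,+\infty[$. Put
$$v=\frac1t\log(|h|^2+e^{-2t}),\qquad\Psi=\theta\,\zeta(v).$$
The measure in question is at most $I$. Since $\Psi$ vanishes where $|h|^2>e^{-t}$, (\ref{tail}) gives $\overline I\leq Ce^{-ct}$. The function $v$ is smooth, psh and bounded independently of $t$. Hence
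$$\pm dd^c\Psi\leq C\,dd^c\big(|\lambda|^2+|y|^2+e^v\big),\qquad|\Psi|_{C^2}\leq e^{Ct}.$$
We conclude with Lemma \ref{smoothing}, where $s$ is the integer part of a large constant times $n+t$.
\end{proof}

\begin{Lem}\label{deviation}
Let $A>0$. For $N\geq2$ and every function $\psi$ on $\Lambda\times Y$ with $\|\psi\|_\infty\leq1$ and with Lipschitz constant at most $N^A$,
$$\mu\Big(\Big\{\lambda\in W:\Big|\sum_{n<N}\psi(x_n)-N\overline\psi(\lambda)\Big|>N^{2/3}\Big\}\Big)\leq CN^{-2}.$$
\end{Lem}

\begin{proof}
Put $\psi_0=\psi-\overline\psi$. By (\ref{bar}), $|\psi_0|_{C^{\alpha/2}}\leq CN^A$. Let $\theta\geq0$ be a cut-off function equal to $1$ on $W$, let $b=\lceil A'\log N\rceil$, and let $\mathcal P$ be the intersection of $[b,N[$ with a residue class modulo $b$. Expand
$$\int\theta\,\Big(\sum_{n\in\mathcal P}\psi_0(x_n)\Big)^{14}d\mu .$$
Consider a term in which some index occurs exactly once. After grouping equal indices, Proposition \ref{weak} applies to it with $\overline\Phi=0$ and $\Delta\geq b$. So this term is at most $CN^{14A}(Nd^{-b})^{\alpha/4}\leq CN^{-14}$, if $A'$ is large. There are $O(N^7)$ other terms, and each is bounded. Thus the sum over $\mathcal P$ has norm $O(\sqrt N)$ in $L^{14}(\theta\mu)$. Adding the $b$ classes and the first $b$ terms, we see that $\sum_{n<N}\psi_0(x_n)$ has norm $O(\sqrt N\log N)$. Markov's inequality gives the bound $CN^{-7/3}(\log N)^{14}$.
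\end{proof}

Let $\xi$ be one of the functions $H$ and $-J$, or the analogous function for a single factor of $Y$. Then $e^{-\xi}$ is Lipschitz and $-C\leq\xi\leq C-J$. The truncation $\xi_t=\min(\xi,t)$ has Lipschitz constant $O(e^t)$, and $0\leq\overline\xi-\overline{\xi_t}\leq Ce^{-ct}$ by (\ref{tail}). In particular $\overline\xi$ is continuous. For any large enough constant $A$, we apply Lemma \ref{deviation} to $\xi_t/(C+t)$ with $t=A\log N$, and we obtain
\begin{equation}\label{devxi}
\mu\Big(\Big\{\lambda\in W:\Big|\sum_{n<N}\xi_{A\log N}(x_n)-N\overline\xi(\lambda)\Big|>N^{3/4}\Big\}\Big)\leq CN^{-2}.
\end{equation}

\subsection{Proof of Theorem \ref{typical}}

Assertion (1) follows from Lemma \ref{deviation} and the Borel--Cantelli lemma, applied to a countable dense set of smooth functions on $Y$.

\medskip

We prove (2). By Lemma \ref{recurrence} and the Borel--Cantelli lemma, if $A$ is large, then for almost every $\lambda\in W$ there is $n(\lambda)$ such that $J(x_n)\geq-(A-1)\log n$ for $n\geq n(\lambda)$. So the visits to the critical set are finite in number. Moreover, for $N$ large we have $\xi(x_n)=\xi_{A\log N}(x_n)$ whenever $n(\lambda)\leq n<N$. With (\ref{devxi}), we deduce that almost everywhere
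$$\frac1N\sum_{n(\lambda)\leq n<N}\xi(x_n)\longrightarrow\overline\xi(\lambda).$$
The choice $\xi=-\log|\Jac f_\lambda(y_i)|$ gives the first formula. For the second one, we apply the same result to the family $(f_\lambda^p)$, which has the same measures $\mu$ and $\fm_\lambda$, and to $\xi=\log\|(Df_\lambda^p(y_i))^{-1}\|$. We cut the orbit into blocks of length $p$. The two incomplete blocks contribute $O(\log n)$, so that
$$\limsup_{n\to\infty}\frac1n\log\|(Df_\lambda^n(z))^{-1}\|\leq\frac1p\int\log\|(Df_\lambda^p)^{-1}\|\,d\mu_{f_\lambda}.$$
The right-hand side tends to $-\chi_{\min}(f_\lambda)$ as $p\to\infty$.

\medskip

We prove (3) by computing moments. By linearity and by density in $L^1(\mu)$, we may assume that we are in the local setting and that $\mu'=\theta\mu$, with $\theta$ smooth and compactly supported. By (\ref{bar}), we may assume that $\overline\psi=0$ and $\psi\in C^\nu$ with $0<\nu\leq1$. For $n\in\Zz$, let $c_n(\lambda)=\langle\fm_\lambda,\psi\cdot\psi\circ F^{|n|}\rangle$. We have
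$$|c_n(\lambda)|\leq Ce^{-c|n|},\qquad V=\sum_{n\in\Zz}c_n .$$
Indeed, the inequality is Proposition \ref{weak} for the constant family $f_\lambda$ over the parameter space $Y$, with $\fa_0={\rm id}$. The constants there depend only on bounds for $g$ and $F$, so they are uniform in $\lambda$.

Fix $r\geq1$, and put $b_j=A^j\log N$ for a large constant $A$. We may discard the times $n<b_{r+1}$, since they contribute $O(\log N)$ to the Birkhoff sum. The $r$-th moment of the remaining sum is the sum of the integrals $\int\prod_{i=1}^r\psi(x_{n_i})\,d\mu'$ over all $r$-tuples of integers in $[b_{r+1},N[$.

Given such a tuple, arrange it in increasing order. There are $r-1$ gaps between consecutive terms, so there is a first $j\in\{1,\dots,r\}$ such that no gap lies in $]b_j,b_{j+1}]$. Cutting at the gaps larger than $b_{j+1}$ divides the tuple into clusters $\mathcal C$ of diameter at most $rb_j$. If $n_{\mathcal C}$ is the first time of $\mathcal C$, the product over $\mathcal C$ is $\psi_{\mathcal C}(x_{n_{\mathcal C}})$, where $\psi_{\mathcal C}=\prod_{i\in\mathcal C}\psi\circ F^{n_i-n_{\mathcal C}}$. Proposition \ref{weak} gives
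$$\left|\int\prod_i\psi(x_{n_i})\,d\mu'-\int\prod_{\mathcal C}\overline{\psi_{\mathcal C}}\,d\mu'\right|\leq CM^{r^2b_j}\big(Nd^{-Ab_j}\big)^{\nu/2}\leq CN^{-r}$$
if $A$ is large. These errors add up to $O(1)$.

If some cluster has a single element, the main term vanishes. The tuples with no such cluster, but with a cluster of at least three elements, have at most $(r-1)/2$ clusters. Their number is $O(N^{(r-1)/2}(\log N)^r)=o(N^{r/2})$. Hence the normalized moments of odd order tend to $0$.

For $r=2p$, there remain the tuples whose clusters are $p$ pairs $\{i,i'\}$. Their main term is $\int\prod c_{n_i-n_{i'}}\,d\mu'$. Fix one of the $(2p-1)!!$ pairings. If the clusters of a tuple are not given by this pairing, then either two paired times differ by more than $b_1$, or two times from different pairs differ by at most $b_{r+1}$. By the decay of $c_n$, the sum of $\prod|c_{n_i-n_{i'}}|$ over such tuples is $o(N^p)$. So we can sum over all tuples, and each pairing contributes $N^p\int V^pd\mu'+o(N^p)$. The normalized moment of order $2p$ therefore tends to $(2p-1)!!\int V^pd\mu'$. These limits are the moments of $\int\mathcal N(0,V)\,d\mu'$, and they determine this law because $V$ is bounded. \qed

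\section{Proof of Theorem \ref{main}}

\subsection{Removing the polynomial factor}

The factor $1+n$ in (\ref{onestep}) comes from the number of scales between $I_0$ and $I_{s_n}$. We will show that the contributions of these scales are summable. For this, we need to know that $F$ expands the fibers outside a small set, for a whole class of measures. We keep the notation of paragraphs \ref{background} and \ref{first}.

\begin{Lem}\label{expansion}
After replacing $\Lambda$ by a small ball around any given parameter, there is an integer $N\geq1$ with the following property. For every compact subset $E$ of a chart $D$ and every $0<\gamma\leq1$, there are $C,\eta>0$ such that
$$\sigma\big(E\cap\{\|(D_yF^{Nj})^{-1}\|>e^{-j}\}\big)\leq Cj^{-1-\eta}$$
for all $j\geq1$ and all measures $\sigma=S\wedge dd^cv_1\wedge\dots\wedge dd^cv_m$, where the $v_i$ are psh on $D$ and $|v_i|_{C^\gamma}\leq1$.
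\end{Lem}

Here the norm is $+\infty$ at critical points. We postpone the proof to paragraph \ref{proofexp}, and we first deduce Theorem \ref{main}.

In view of the proof of Proposition \ref{weak}, it suffices to prove (\ref{onestep}) without the factor $1+n$, for the function $\Psi$ in (\ref{Psi}). This question is local, so we can take $\Lambda$ as in Lemma \ref{expansion}. By (\ref{ends}), both $|I-I_{s_n}|$ and $|I_0-\overline I|$ are at most $Cd^{n'-n}$. It is therefore enough to prove that
\begin{equation}\label{goal}
|I_s-I_{s+1}|\leq Cd^{-n}\big(d^{n'}e^{-\alpha s}+(1+s)^{-1-\eta}\big)\qquad\text{for }0\leq s<s_n .
\end{equation}

Let $Z_s$ be the tube defined by $t\in\mathbb B$ in the coordinates (\ref{coord}). We replace the $l$ factors $dd^cP_{i,s}$ by $dd^cP_{i,s+1}$ one at a time, in increasing order of $i$, and we use Stokes' formula. This writes $I_s-I_{s+1}$ as a sum of $l$ terms
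$$\int(P_{i,s}-P_{i,s+1})\,dd^c\Psi\wedge Q\wedge S,$$
where $Q$ is the product of $R$ and of $l-1$ forms $dd^cP_{i',s}$ or $dd^cP_{i',s+1}$. The function $P_{i,s}-P_{i,s+1}$ is $O(d^{-n})$, and it is supported in $\{|t_i|\leq1\}$. For $i'\neq i$, the current $Q$ contains one of the factors $(dd^cP_{i',s})^q$, $(dd^cP_{i',s+1})^q$, which are supported in $\{|t_{i'}|\leq1\}$. So (\ref{ddcPsi}) gives
\begin{equation}\label{split}
|I_s-I_{s+1}|\leq Cd^{-n}\sum_Q\int_{E\cap Z_s}(dd^cw+\omega_Y)\wedge Q\wedge S .
\end{equation}

\medskip
\noindent{\bf The horizontal term.} We claim that for every bounded smooth psh function $v$ of $\lambda$ alone,
\begin{equation}\label{horizontal}
\int_{E\cap Z_s}dd^cv\wedge Q\wedge S\leq Ce^{-\alpha s}\|v\|_\infty .
\end{equation}
We may assume $\|v\|_\infty=1$. In the coordinates (\ref{coord}), the forms $dd^cP_{i,s}$ and $dd^cP_{i,s+1}$ are at most $Cd^{-n}dd^c|t|^2$, and $S=d^{ln}\bigwedge_i(dd^cG_i^{\varepsilon t})^q$. Let $\theta\geq0$ be a fixed cut-off function on $\Lambda\times\Cc^l$, equal to $1$ on the product of the projection of $E$ with $\mathbb B$. The left-hand side of (\ref{horizontal}) is at most
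$$Cd^n\int_{\Lambda\times\Cc^l}\theta\;dd^cv\wedge(dd^c|t|^2)^{l-1}\wedge R\wedge\bigwedge_i(dd^cG_i^{\varepsilon t})^q .$$
If we replace each $G_i^{\varepsilon t}$ by $G_i$, this integral becomes zero. Indeed, $dd^cv\wedge R\wedge\bigwedge_i(dd^cG_i)^q$ has bidegree $(m+1,m+1)$ and involves only the variable $\lambda\in\Cc^m$. By (\ref{Gt}) and Lemma \ref{CLN}, the replacement changes the integral by at most $C\varepsilon^\alpha d^{-n}$. This proves (\ref{horizontal}). With $v=w$, we obtain the first term of (\ref{goal}).

\medskip
\noindent{\bf The vertical term.} Let $\sigma=\omega_Y\wedge Q\wedge S$. It remains to show that $\sigma(E\cap Z_s)\leq C(1+s)^{-1-\eta}$.

Since $s\leq s_n\leq C(1+n)$, the function
$$P_{i,s}-G_i=d^{-n}\Big(\phi_s(\widetilde a_{i,n},y_i)-\log\|\widetilde a_{i,n}\|-g(\lambda,[\widetilde a_{i,n}])\Big)$$
has sup norm $O((1+n)d^{-n})$ and $C^\alpha$ norm $O(e^{Cn})$ on $D$. The same is true with $s+1$ in place of $s$. Now $|u|_{C^{\kappa\alpha}}\leq C\|u\|_\infty^{1-\kappa}|u|_{C^\alpha}^\kappa$ for $0<\kappa<1$. Taking $\kappa$ small, we find $\gamma>0$ such that all the potentials of $\omega_Y\wedge Q$ are bounded in $C^\gamma$, independently of $n$ and $s$. So Lemma \ref{expansion} applies to $\sigma$ with uniform constants.

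Consider a point where $\|(D_yF^{Nj})^{-1}\|\leq e^{-j}$. If $DF^{Nj}$ sends the tangent vector $(\dot\lambda,\dot y)$ to $(\dot\lambda,\dot y')$, then $|\dot y|\leq e^{-j}(|\dot y'|+M^{Nj}|\dot\lambda|)$. At such a point we thus have
\begin{equation}\label{pointwise}
\omega_Y\leq Ce^{-2j}\big((F^{Nj})^*\omega_Y+M^{2Nj}\beta\big).
\end{equation}
Put $\widehat g(\lambda,y)=\sum_ig(\lambda,y_i)$. Then $(F^{Nj})^*\omega_Y=d^{Nj}\sum_i\widehat T_i-dd^c(\widehat g\circ F^{Nj})$. Let $\theta\geq0$ now be a cut-off function in $D$, equal to $1$ on $E$. Since $\widehat T_i\wedge S=0$, we get
\begin{equation}\label{mass}
\int\theta\,(F^{Nj})^*\omega_Y\wedge Q\wedge S=-\int(\widehat g\circ F^{Nj})\,dd^c\theta\wedge Q\wedge S\leq C,
\end{equation}
with $C$ independent of $j$. We combine Lemma \ref{expansion}, (\ref{pointwise}), (\ref{mass}), and (\ref{horizontal}) for $v=|\lambda|^2$. For every $j\geq1$, this yields
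$$\sigma(E\cap Z_s)\leq C\big(j^{-1-\eta}+e^{-2j}+M^{2Nj}e^{-\alpha s}\big).$$
The choice $j=1+\lfloor\alpha s/(4N\log M)\rfloor$ gives the required bound. This proves (\ref{goal}), and Theorem \ref{main} follows. \qed

\subsection{Proof of Lemma \ref{expansion}}\label{proofexp}

The measure $\sigma$ in the lemma is itself a measure of the type $\mu$. To see this, take $D$ as parameter space, with the map $f_\lambda$ and the marked points $y_1,\dots,y_k$ at the parameter $(\lambda,y)$, and take $R=dd^cv_1\wedge\dots\wedge dd^cv_m$. The bifurcation currents are then the $\widehat T_i$. So the results of Section 1 apply to the $F$-orbits of points distributed according to $\sigma$, and the constants in Lemma \ref{recurrence} and in (\ref{devxi}) do not depend on $\sigma$. These estimates do not control the first $O(\log j)$ iterates well enough. The first two steps below deal with those iterates.

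\medskip
\noindent{\bf Step 1: choice of $N$.} Let $\mathcal S$ be the part of the support of $S$ above $\overline\Lambda$. It is compact, and $F(\mathcal S)\subset\mathcal S$ by (\ref{S}). We claim that
\begin{equation}\label{order}
\max_{x\in\mathcal S}\ {\rm ord}_x(\Jac F^N)=o(d^N),
\end{equation}
where ${\rm ord}_x$ is the order of vanishing in all the variables $(\lambda,y)$.

Suppose not. Then, along a subsequence, there are points $x^N\in\mathcal S$ which converge to some $x\in\mathcal S$ and at which the order is at least $cd^N$. Recall that
$$|\Jac f_\lambda^N([z])|=d^{-N}\,|\det D\widetilde f^N_\lambda(z)|\,\big(\|z\|/\|\widetilde f_\lambda^N(z)\|\big)^{q+1}.$$
So, on a fixed coordinate ball around $x$, we have $\log|\Jac F^N|=\log|h_N|+O(d^N)$, where $h_N$ is holomorphic and $\log|h_N|\leq Cd^N$. By the Schwarz lemma,
$$\log|\Jac F^N(x')|\leq cd^N\log|x'-x^N|+Cd^N$$
for $x'$ near $x$. Hence $\log|\Jac F^N|\leq-d^N$ on a fixed neighborhood of $x$, for infinitely many $N$. This neighborhood has positive mass for the trace measure $S\wedge(dd^c(|\lambda|^2+|y|^2))^m$. But almost no orbit for this measure meets the critical set, since it does not charge proper analytic sets. So $\frac1N\log|\Jac F^N|$ has a finite limit almost everywhere, by Theorem \ref{typical}(2). This contradiction proves (\ref{order}).

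Let $\lambda_0$ be the given parameter. By (\ref{order}) and the inequality $\chi_{\min}(f_{\lambda_0})>0$, we can fix $N$ such that
$$\max_{x\in\mathcal S}\ {\rm ord}_x(\Jac F^N)\leq d^N-3,\qquad\int\log\|(D_yF^N)^{-1}\|\,d\fm_{\lambda_0}<-2 .$$
For the rest of the proof, we replace $F$ by $F^N$ and $d$ by $d^N$, and we change $J$, $H$, $M$ accordingly. The current $S$ is unchanged. As $\overline H$ is continuous, we can shrink $\Lambda$ so that $\overline H\leq-2$ on $\Lambda$. Put $p=d-1\geq2$.

\medskip
\noindent{\bf Step 2: the first iterates.} We show that for $i\geq0$ and $t\geq0$,
\begin{equation}\label{early}
\sigma\big(E\cap\{J\circ F^i<-t\}\big)\leq C\exp\Big(Ci-\frac{ct}{(i+1)p^i}\Big).
\end{equation}
Skoda's theorem says that $e^{-2u}$ is integrable near any point where the psh function $u$ has Lelong number less than $1$ (see \cite{Sk}). Since $\Jac F$ vanishes to order at most $p-2$ on $\mathcal S$, the function $|\Jac F|^{-2/(p-1)}$ is integrable on a neighborhood $\mathcal U$ of $\mathcal S$. For an open set $O\subset\mathcal U$, H\"older's inequality and the change of variables formula give
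$$\vol(O)\leq\Big(\int_O|\Jac F|^2\Big)^{1/p}\Big(\int_{\mathcal U}|\Jac F|^{-2/(p-1)}\Big)^{1-1/p}\leq C\vol(F(O))^{1/p}.$$

Let $B$ be a ball of radius $\delta M^{-i}$ centered at a point of $E\cap\mathcal S$, where $\delta$ is a small constant. Then $2B\subset D$. Each of the sets $2B,F(2B),\dots,F^i(2B)$ meets $\mathcal S$ and has diameter $O(\delta)$. So each of them is contained in $\mathcal U$ and in some chart. Iterating the last inequality, we obtain
$$\vol(F^i(B))\geq c^{1+p+\dots+p^{i-1}}\vol(B)^{p^i}\geq\exp\big(-C(i+1)p^i\big).$$
By (\ref{tail}), this forces $\sup_BJ\circ F^i\geq-C(i+1)p^i$.

On $2B$ we have $J\circ F^i=v+O(1)$, where $v=\log|h\circ F^i|$ is psh and $v\leq C$. Rescale $B$ to the unit ball. The functions $v/((i+1)p^i)$ then belong to a fixed compact family of psh functions on the ball of radius $2$. The H\"older norms of the potentials of $\sigma$ do not increase in this rescaling. So Lemma \ref{moderate} gives
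$$\sigma\big(B\cap\{J\circ F^i<-t\}\big)\leq C\exp\Big(-\frac{ct}{(i+1)p^i}\Big).$$
The measure $\sigma$ is carried by $\mathcal S$, and $E\cap\mathcal S$ is covered by $Ce^{Ci}$ such balls. This proves (\ref{early}).

\medskip
\noindent{\bf Step 3: conclusion.} Since $p<d$, we can choose $\kappa>0$ and $0<\eta<1/3$ with
$$\kappa\log p\leq1-3\eta,\qquad\kappa\log d\geq1+2\eta .$$
We may assume that $j$ is large. Put $i_0=\lfloor\kappa\log j\rfloor$, and let $A$ be a large constant. Consider the following conditions on a point $x\in E$:
\begin{enumerate}
\item[(a)] $J(F^ix)\geq-j^{1-\eta}$ for $0\leq i\leq i_0$;
\item[(b)] $J(F^ix)\geq-(A-1)\log j$ for $i_0<i<j$;
\item[(c)] $\sum_{i<j}\min\big(H(F^ix),A\log j\big)\leq-2j+j^{3/4}$.
\end{enumerate}
We have $p^{i_0}\leq j^{1-3\eta}$. So, by (\ref{early}), condition (a) fails on a set of $\sigma$-measure at most $Cj^C\exp(-cj^{\eta})$. By Lemma \ref{recurrence}, condition (b) fails on a set of measure at most
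$$C\sum_{i_0<i<j}\big(j^{-c(A-1)}+(i+A\log j)d^{-i}\big)\leq Cj^{-2}+Cj^{-1-2\eta}\log j .$$
By (\ref{devxi}) and the inequality $\overline H\leq-2$, condition (c) fails on a set of measure at most $Cj^{-2}$. So the three conditions hold outside a set of measure $Cj^{-1-\eta}$.

Suppose that they hold at $x$. Since $H\leq C-J$, condition (b) shows that the truncation in (c) has no effect for $i>i_0$. Using (a) for $i\leq i_0$, we get
$$\log\|(D_yF^j(x))^{-1}\|\leq\sum_{i<j}H(F^ix)\leq-2j+j^{3/4}+(i_0+1)(C+j^{1-\eta})\leq-j .$$
This proves Lemma \ref{expansion}. \qed

\subsection{Optimality of the rate}\label{optimal}

Let $\Lambda$ be the elliptic curve $\Cc/(\Zz+\sqrt{-d}\,\Zz)$, and let $f$ be the Latt\`es map of degree $d$ defined by $f(\wp(\lambda))=\wp(\sqrt{-d}\,\lambda)$. Take the constant family $f_\lambda=f$ with the marked point $a=\wp$. Then $\mub$ is the Haar measure of mass $2$, and $\fa_n(\lambda)=\wp((\sqrt{-d})^n\lambda)$. Let $\psi\neq0$ be a smooth function on $\Pp^1$ with $\int\psi\,d\mu_f=0$, and put $\Phi_n(\lambda,y)=\psi(\fa_n(\lambda))\,\psi(y)$. We have
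$$\overline{\Phi_n}=0,\qquad|\Phi_n|_{C^\nu}\leq Cd^{n\nu/2},\qquad\int\Phi_n(\lambda,\fa_n(\lambda))\,d\mub=2\int\psi^2d\mu_f>0 .$$
So $d^{-\Delta\nu/2}$ cannot be replaced by $o(d^{-\Delta\nu/2})$ in Theorem \ref{main}, even for $r=1$.

\section{Proof of the Corollaries}

\subsection{Proof of Corollary \ref{corDT}}

Put $\varphi(\lambda)=\Phi(\lambda,\fa_{n_1}(\lambda),\dots,\fa_{n_r}(\lambda))$ and $v=d^{-ln}(\fa_n)_*\varphi$. The function $v$ is continuous outside a proper algebraic subset of $Y$, which $\sigma$ does not charge. It is zero if $\fa_n$ is not dominant. As in \cite{DT}, the first integral of the statement is by definition $\int\psi\,v\,d\sigma$. Let $p'$ be the exponent conjugate to $p$. By H\"older's inequality and interpolation, it suffices to prove that
\begin{equation}\label{Lp}
\Big|v-\int\overline\Phi\,d\mub\Big|_{L^{p'}(\sigma)}\leq Cd^{-\Delta\nu/2}|\Phi|_{C^\nu}\qquad\text{for }\nu=0\text{ and }\nu=2 .
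\end{equation}

Embed $\Lambda$ in a projective space, let $\omega_\Lambda$ be the induced K\"ahler form, and put $\Theta=\omega_\Lambda+\sum_{j=1}^r\fa_{n_j}^*\omega_Y$. On a Zariski open set, the components of $\fa_n$ are given by homogeneous polynomials of degree at most $e_n$, where $e_{n+1}\leq d\,e_n+C$. So $e_n=O(d^n)$. B\'ezout's inequality gives, as in Lemma 3 of \cite{DT},
$$\int_\Lambda\fa_n^*\omega_Y^l\leq Cd^{ln},\qquad\int_\Lambda\Theta\wedge\fa_n^*\omega_Y^{l-1}\leq Cd^{n_r+(l-1)n}.$$
The first bound shows that $|v|\leq C\|\Phi\|_\infty$. This is the case $\nu=0$.

Assume now $|\Phi|_{C^2}\leq1$, so that $\pm dd^c\varphi\leq C\Theta$. We push this inequality forward, using a smooth compactification of $\Lambda$ to which the embedding and all the maps involved extend holomorphically. We get $\pm dd^cv\leq Cd^{-ln}(\fa_n)_*\Theta$. The right-hand side is a positive closed current of mass $O(d^{n_r-n})$. Let $\Omega$ be the probability measure proportional to $\omega_Y^l$. Then $d^{n-n_r}(v-\int v\,\Omega)$ belongs to a bounded family of dsh functions on $Y$. Such a family is uniformly exponentially integrable with respect to $\sigma$ (see paragraph 1.1 of \cite{DT}). Therefore
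$$\Big|v-\int v\,\Omega\Big|_{L^{p'}(\sigma)}\leq Cd^{n_r-n}.$$
Next, $\int v\,\Omega=d^{-ln}\int\varphi\,\fa_n^*\Omega$. Locally, $d^{-ln}\fa_n^*\Omega=\bigwedge_i(dd^cd^{-n}\log\|\widetilde a_{i,n}\|)^q$, and these potentials differ from the $G_i$ by $O(d^{-n})$. A partition of unity, Lemma \ref{CLN} and (\ref{wn}) give
$$\Big|\int v\,\Omega-\int\varphi\,d\mub\Big|\leq Cd^{n_r-n}.$$
Finally, $|\int\varphi\,d\mub-\int\overline\Phi\,d\mub|\leq Cd^{-\Delta}$ by Theorem \ref{main}; this difference is zero when $r=0$. This proves (\ref{Lp}). \qed

\subsection{Proof of Corollary \ref{corCE}}

Let $k$ be the dimension of the moduli space: $k=2d-2$ for rational maps and $k=d-1$ for polynomials. The bifurcation measure is, up to normalization, $(dd^cL)^k$. As $L$ is continuous, this measure does not charge proper analytic sets. Outside such a set, the moduli space is covered by countably many balls $\Lambda$, each of which carries a holomorphic family with marked critical points $c_1,\dots,c_k$ (the finite ones for polynomials). On such a ball, $dd^cL=\sum_iT_{c_i}$ and $T_{c_i}^2=0$ (see \cite{DeM} and \cite{DF}). So the bifurcation measure is a constant multiple of $\mu=T_{c_1}\wedge\dots\wedge T_{c_k}$.

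We may assume that $\mu\neq0$ on $\Lambda$. Then no relation $f_\lambda^n(c_i(\lambda))=c_j(\lambda)$ with $n\geq1$ holds identically. Indeed, it would give $d^nT_{c_i}=T_{c_j}$, and hence $\mu=0$, whether or not $i=j$. These relations thus define countably many proper analytic sets, which have zero measure. So, for almost every $\lambda$, the orbits of the critical values $f_\lambda(c_i(\lambda))$ avoid the critical set. The corollary now follows from assertions (1) and (2) of Theorem \ref{typical}, with $q=1$ and $a_i=c_i$. \qed

\end{document}
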